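# The Self-Acceleration of a Rigid Body in a Perfect Fluid with Vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a rigid body of arbitrary shape and circulation, guided without friction along a planar channel whose perfect fluid carries a periodic flow. We show that a fast body feels a mean force $F$ which does not depend on its speed. This force is the energy per unit length that the flow loses under the holonomy of the Neumann connection. If $F>0$, the body accelerates forever: for the full nonlinear Euler equations its speed is asymptotic to $Ft/M$, where $M$ is the virtual mass. No faster order of growth is possible with bounded vorticity. We prove that $F>0$ for every body in a row of cellular vortices, and for suitably placed small bodies in every flow that is not parallel. For symmetric bodies in symmetric flows the guide can be removed.

## 1 Introduction

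We study the long-time motion of a rigid body in a two-dimensional perfect fluid with ambient vorticity. Without such vorticity the answer is classical. A body in uniform translation feels no drag, which is d'Alembert's paradox, and circulation only adds the Kutta–Zhukowski lift, which does no work. Vankerschaver, Kanso and Marsden [2010] identified this lift with the curvature of the ***Neumann connection***, the rule that assigns to each motion of the body the potential flow it generates. They proposed general distributions of vorticity, and locomotion among vortices, as the next problems. A basic question there is whether a body with no moving parts can draw on the energy of the vortices indefinitely.

There is physical evidence that passive bodies can gain energy in this way. Beal et al. [2006] observed a dead fish advancing upstream in a vortex wake. Oskouei and Kanso [2013] found periodic upstream motions in a point vortex model, and Eames, Landeryou and Flór [2007] analyzed encounters with single vortices. A wing which sheds vorticity produces thrust in an oscillating stream (Katzmayr [1922]). Closest to our mechanism is the work of Onuki [2022], who showed in a truncated statistical model that a prescribed cyclic motion of the boundary extracts energy from a flow of negative temperature. For the coupled Euler equations, global solutions with decaying vorticity were constructed by Ortega, Rosier and Takahashi [2007] and Glass, Lacave and Sueur [2014], among others. To our knowledge, no solution was known in which the pressure of the fluid alone drives the speed of the body to infinity.

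In this paper we find such solutions and determine their asymptotics. The body moves along a channel in which the fluid ahead has a periodic vorticity $\omega_*$. The potential flow of a passing body displaces the particles at height $y$ by an amount $d(y)$, the ***drift*** of Darwin [1953]. Writing $\mathcal E$ for kinetic energy per unit length, we define the ***thrust***

$$F=\mathcal E\big(\omega_*(x,y)\big)-\mathcal E\big(\omega_*(x-d(y),y)\big). \tag{1.1}$$

We prove that a fast body gains kinetic energy $F$ per unit distance, up to an error that vanishes at high speed. If $F>0$ and the initial speed is large enough, then

$$\lim_{t\to\infty}\frac{V(t)}{t}=\frac FM, \tag{1.2}$$

where $V$ is the speed and $M$ is the mass plus the added mass (Theorem 4.3). The initial vorticity may differ from $\omega_*$ by a large perturbation, provided that this decays exponentially ahead of the body. The flow $\omega_*$ need not be stable.

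Positive thrust is not exceptional (Theorem 5.4). Every body has $F>0$ in a row of cellular vortices, and every periodic flow that is not parallel gives $F>0$ to some small body. Thus d'Alembert's conclusion $F=0$ holds for all bodies exactly when the flow is parallel. We also show that arbitrarily weak vortices can give unbounded speed to a free symmetric body.

The approximation behind (1.1), that a fast body transports vorticity by its potential flow alone, goes back to Lighthill [1956] and to the rapid distortion theory of Hunt [1973]. Our task is to justify it for all time, although the wake may become arbitrarily complicated. Two facts make this possible. The force along the channel contains no term that grows with $V$, and a fast body outruns the disturbances it creates. Throughout, sideways motion and rotation are prevented either by a guide or by symmetry.

**Outline of this Paper.** In section 2 we reduce the equations to a transport equation coupled to a scalar equation for $V$. In section 3 we describe the drift and compute the work done by purely transported vorticity. The force law and (1.2) are proved in section 4, and the sign of $F$ is determined in section 5. Section 6 lists open questions, and appendix A contains the elliptic estimates.

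## 2 Body-Fluid Interactions in a Channel

Let $\mathcal C=\mathbb R\times(-1,1)$, with points $z=(x,y)$, and put $e=(1,0)$. The body $\mathcal B\subset\mathcal C$ is diffeomorphic to a closed disc and has mass $m>0$. The fluid has unit density. At time $t$ the body occupies $\mathcal B+X(t)e$, where $X(0)=0$ and $\dot X=V$.

**The Equations of Motion.** We use coordinates that move with the body, so that the fluid domain $\mathcal F=\mathcal C\setminus\mathcal B$ is fixed. The velocity $u$ is measured relative to the channel. If $n$ is the unit normal pointing out of the fluid, the equations are

$$
\begin{gathered}
\partial_tu+((u-Ve)\cdot\nabla)u+\nabla p=0,\qquad \operatorname{div}u=0,\\
u\cdot n=Vn_1\ \text{ on }\partial\mathcal F,\qquad m\dot V=\oint_{\partial\mathcal B}p\,n_1\,ds .
\end{gathered}\tag{2.1}
$$

We require zero flux through the cross-sections that miss $\mathcal B$. By a ***solution*** we mean a smooth solution for which $u$ and its derivatives are bounded on bounded time intervals.

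**The Kirchhoff Decomposition.** Write $a^\perp=(-a_2,a_1)$ and $\nabla^\perp=(-\partial_y,\partial_x)$. For a bounded function $\omega$ and a number $\Gamma$, let $\psi[\omega,\Gamma]$ be the bounded solution of

$$\Delta\psi=\omega,\qquad \psi=0\text{ on the walls},\qquad \psi\text{ constant on }\partial\mathcal B,\qquad -\oint_{\partial\mathcal B}\partial_n\psi\,ds=\Gamma. \tag{2.2}$$

The field $v[\omega,\Gamma]=\nabla^\perp\psi[\omega,\Gamma]$ has vorticity $\omega$ and circulation $\Gamma$, and it is tangent to $\partial\mathcal F$.

Let $h=\nabla^\perp\eta$ be the potential flow generated by a unit translation. Thus $\eta$ is harmonic and vanishes on the walls, $\eta+y$ is constant on $\partial\mathcal B$, and $h$ has no circulation. Consequently $h=\nabla\Phi$ for a single-valued $\Phi$. By appendix A, $\eta$ and its derivatives are $O(e^{-|x|/2})$. We put

$$b=h-e,\qquad m_a=\int_{\mathcal F}|h|^2,\qquad M=m+m_a .$$

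The field $b$ is the potential flow as seen from the body, and it is tangent to $\partial\mathcal F$.

Every solution has the form $u=Vh+v$ with $v=v[\omega,\Gamma]$, where $\omega=\operatorname{curl}u$. The circulation $\Gamma$ is constant by Kelvin's theorem.

**Proposition 2.1.** *The equations (2.1) are equivalent to*

$$\partial_t\omega+(Vb+v)\cdot\nabla\omega=0,\qquad M\dot V=f(v):=\int_{\mathcal F}v\cdot(v\cdot\nabla)h. \tag{2.3}$$

*They have a global solution for every $V(0)$, every $\Gamma$, and every smooth initial vorticity $\omega_0$ that is bounded together with its derivatives. Every solution satisfies*

$$|\dot V|\le C(\|\omega_0\|_\infty+|\Gamma|)^2. \tag{2.4}$$

*Proof.* Put $w=u-Ve=Vb+v$, which is divergence-free and tangent to the boundary. The first equation of (2.3) is the curl of Euler's equation.

For the second, multiply Euler's equation by $h$ and integrate. This is legitimate because $p$ grows at most linearly in $x$. The field $\partial_tv$ is orthogonal to $h$, since $\partial_t\psi$ is constant on $\partial\mathcal B$ and $h$ has no circulation. Also $\int\nabla p\cdot h=\oint p\,n_1$. Hence

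$$M\dot V=\int u\cdot(w\cdot\nabla)h=V\!\int h\cdot(w\cdot\nabla)h+V\!\int v\cdot(b\cdot\nabla)h+f(v).$$

The first integral on the right is $\frac12\int w\cdot\nabla|h|^2=0$. Since $\nabla h$ is symmetric, the second is $\frac12\int v\cdot\nabla(|b|^2-1)=0$.

Conversely, if (2.3) holds with $\Gamma$ constant, then $\partial_tu+(w\cdot\nabla)u$ has no curl and no circulation around $\mathcal B$. It therefore equals $-\nabla p$ for some $p$, and the same computation gives Newton's law. The bound (2.4) follows from Lemma A.1(a), since $\|\omega\|_\infty$ is conserved.

Existence follows by the method of Yudovich [1963]. Solve (2.3) on time steps of length $1/N$, freezing $v$ at the start of each step. By (2.4) and Lemma A.1(a), the transporting fields are uniformly bounded and log-Lipschitz on bounded time intervals. Their flows and inverse flows are thus uniformly Hölder continuous. A subsequence converges locally uniformly, and Lemma A.1(c) lets us pass to the limit. The limiting vorticity is Hölder continuous, so $v$ is Lipschitz by Schauder's estimates. Higher regularity follows by the usual induction. ∎

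We will not need uniqueness, since our estimates apply to every solution. The formula for $f$ is the counterpart, for the body, of the energy identity (8) in Onuki [2022].

**The Ambient Flow.** A ***current*** is a smooth, spatially periodic Euler flow in the empty channel which is steady or travels at a constant speed $c$. It is given by a stream function $\psi_*$, of period $\ell$ in $x$ and zero on the walls, such that

$$(u_*-ce)\cdot\nabla\omega_*=0,\qquad u_*=\nabla^\perp\psi_*,\qquad \omega_*=\Delta\psi_* . \tag{2.5}$$

Every smooth periodic steady flow becomes a current in the frame where its flux vanishes. A current is ***parallel*** if $\partial_x\psi_*\equiv0$.

We write $\langle\cdot\rangle$ for the average over a period in $x$. For a bounded periodic $\omega$ on $\mathcal C$ we put

$$\mathcal E(\omega)=\frac12\int_{-1}^1\langle|\nabla\psi|^2\rangle\,dy,$$

where $\psi$ is periodic, solves $\Delta\psi=\omega$ and vanishes on the walls.

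For $K>0$, let $\mathcal D_K$ be the class of initial data with

$$\|\omega_0\|_\infty\le K,\qquad|\Gamma|\le K,\qquad\int_{\mathcal F}e^{x/4}(\omega_0-\omega_*)^2\le K .$$

No smallness or symmetry is assumed. Behind the body, $\omega_0$ may be unrelated to $\omega_*$.

## 3 Drift as Holonomy

The field $Vh$ is the horizontal lift of the body velocity for the Neumann connection. Parallel transport over a distance $s$ therefore moves the fluid, as seen from the body, by the flow $Z^s$ of $b$. We first describe this flow, and then compute the force exerted by vorticity which follows it.

**The Drift.** We have $b=\nabla^\perp\Psi$ with $\Psi=y+\eta$. Let $q_*$ be the value of $\Psi$ on $\partial\mathcal B$. The following proposition is essentially classical. Its last identity is Darwin's theorem.

**Proposition 3.1.** *We have $|q_*|<1$. For every other $q\in(-1,1)$, the set $\{\Psi=q\}$ is a single trajectory $z_q(s)$ of $b$. Its parameter can be chosen so that, locally uniformly in $q$,*

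$$z_q(s)+se\longrightarrow\begin{cases}(0,q),&s\to-\infty,\\ (d(q)-d_0,\,q),&s\to+\infty,\end{cases}\qquad d(q):=\int_{\mathbb R}|h(z_q(s))|^2ds,$$

*where $d_0$ is a constant. The function $d$ is continuous away from $q_*$ and unbounded, and $\int_{-1}^1d\,dq=m_a$.*

*Proof.* The harmonic function $\Psi$ is constant on $\partial\mathcal B$ and satisfies $\oint\partial_n\Psi=0$. By Hopf's lemma it cannot attain an extremum there. Hence $|\Psi|<1$ off the walls.

For $q\ne q_*$, the level set avoids $\partial\mathcal F$. It contains no closed curve, since the same argument would make $\Psi$ constant in the fluid enclosed by such a curve. For large $|x|$ it is a graph over $x$, so it has exactly two ends. It has no endpoints, and at least four arcs would meet at a critical point. It is therefore one regular curve, which $b$ traverses from right to left.

Since $h$ decays exponentially, the two limits exist, and they differ by $e\int h_1\,ds$. Along the trajectory,

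$$\frac{d\Phi}{ds}=h\cdot b=|h|^2-h_1 .$$

The limits of $\Phi$ at the ends of the channel do not depend on $y$. Hence $\int h_1\,ds=d(q)-d_0$ for a constant $d_0$. Continuity of $d$ follows from the continuous dependence of trajectories.

Because $\Psi$ is a Hamiltonian for $b$, the variables $(s,q)$ are area-preserving coordinates on $\mathcal F'=\{\Psi\ne q_*\}$. This set has full measure, which gives $\int d=m_a$.

Finally, $b$ has no circulation, so it vanishes somewhere on $\partial\mathcal B$. At that point $|h|=1$. Nearby trajectories in $\mathcal F'$ stay close to it for arbitrarily long times, so $d$ is unbounded. ∎

Up to a translation, the holonomy along the whole channel is thus the shear $(x,y)\mapsto(x+d(y),y)$. This defines the thrust (1.1).

**The Frozen Vorticity.** Define $\tau$ on $\mathcal F'$ by $\tau(z_q(s))=-s$, and put

$$\omega^\xi=\omega_*(\tau+\xi,\Psi),\qquad g(\xi)=f(v[\omega^\xi,\Gamma]).$$

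This is the vorticity obtained by carrying the current in from $x=+\infty$ with the flow of $b$ alone. Indeed $\omega^{\xi+s}=\omega^\xi\circ Z^{-s}$, so that

$$\partial_\xi\omega^\xi+b\cdot\nabla\omega^\xi=0 \tag{3.1}$$

in the weak sense. The map $\xi\mapsto\omega^\xi$ is smooth and $\ell$-periodic with values in $L^\infty$.

**Proposition 3.2.** *For every $\Gamma$, the mean value of $g$ is $F$.*

*Proof.* Write $\omega=\omega^\xi$, $\psi=\psi[\omega,\Gamma]$ and $v=\nabla^\perp\psi$. Let $R$ be a large multiple of $\ell$. Put $\chi(x)=\chi_0(|x|-R)$, where $\chi_0$ is smooth, equals $1$ on $(-\infty,0]$ and vanishes on $[1,\infty)$.

We have $\partial_\xi\psi=\psi[\partial_\xi\omega,0]$. Testing this equation against $\chi\psi$ and using (3.1), we find

$$\frac12\frac{d}{d\xi}\int\chi|v|^2+\int\chi\,\omega\,b\cdot\nabla\psi+\int\chi'\psi\,(\partial_x\partial_\xi\psi+\omega b_1)=0 .$$

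Now $-\omega\nabla\psi=\omega v^\perp=(v\cdot\nabla)v-\frac12\nabla|v|^2$. Since $v$ and $b$ are tangent to the boundary, integration by parts gives

$$\int\chi\,\omega\,b\cdot\nabla\psi=\int\chi\,v\cdot(v\cdot\nabla)h+\int\chi'\Big(v_1\,v\cdot b-\tfrac12b_1|v|^2\Big).$$

We average over $\xi$, which removes the derivative in $\xi$. Denoting this average by a bar, we obtain

$$\overline{\int\chi\,v\cdot(v\cdot\nabla)h}+\int\chi'\,\overline I=0,\qquad I=\psi\,\partial_x\partial_\xi\psi+\psi\omega b_1+v_1\,v\cdot b-\tfrac12b_1|v|^2. \tag{3.2}$$

Let $R\to\infty$. The first term tends to the mean of $g$, and $b\to-e$ on the support of $\chi'$. Put $\omega_\sharp(x,y)=\omega_*(x-d(y)+d_0,y)$. By Proposition 3.1,

$$\omega^\xi(x+R,y)\to\omega_*(x+\xi,y),\qquad\omega^\xi(x-R,y)\to\omega_\sharp(x+\xi,y)$$

boundedly and almost everywhere. The same holds for the derivatives in $\xi$.

By Lemma A.1(a), the corresponding translates of $\psi$ and $\partial_\xi\psi$ are precompact in $C^1_{\rm loc}$. Their limits are bounded solutions of the Dirichlet problem in the empty channel. By uniqueness, the translates of $\psi$ converge to the periodic stream functions of $\omega_*$ and $\omega_\sharp$, evaluated at $(x+\xi,y)$. Those of $\partial_\xi\psi$ converge to the $x$-derivatives of these functions.

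At either end, therefore, $\int\overline I\,dy$ tends to

$$\int\Big\langle\psi\psi_{xx}-\psi\omega-v_1^2+\tfrac12|v|^2\Big\rangle dy=\int\Big\langle-v_2^2+|v|^2-v_1^2+\tfrac12|v|^2\Big\rangle dy,$$

computed for the limiting flow. This is its energy $\mathcal E$. The integral of $\chi'$ is $+1$ behind the body and $-1$ ahead of it. Hence (3.2) becomes $\overline g+\mathcal E(\omega_\sharp)-\mathcal E(\omega_*)=0$. Since $\mathcal E$ is invariant under translations in $x$, this says that $\overline g=F$. ∎

## 4 The Force Law at High Speed

We now compare the true vorticity with the frozen vorticity, uniformly in time. Throughout this section the data lie in $\mathcal D_K$. Constants depend only on $K$, the current and the body.

**The Flow Ahead of the Body.** Let $\xi(t)=X(t)-ct$. In our coordinates the undisturbed current is $\bar\omega(t,z)=\omega_*(x+\xi(t),y)$, and we define $\bar\psi$ and $\bar u$ in the same way. Put $\delta=\omega-\bar\omega$, which is uniformly bounded.

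**Lemma 4.1.** *There are constants $V_1\ge1$ and $C$ such that, if $V\ge V_1$ on $[0,t]$, then*

$$A(t):=\int_{\mathcal F}e^{x/4}\delta(t)^2\le C .$$

*Proof.* By (2.3) and (2.5),

$$\partial_t\delta+(Vb+v)\cdot\nabla\delta=-(Vh+v-\bar u)\cdot\nabla\bar\omega .$$

Let $\zeta(x)$ be a cutoff of compact support which equals $1$ near $\mathcal B$. Then

$$\psi[\omega,\Gamma]-(1-\zeta)\bar\psi=\psi[\delta+\Delta(\zeta\bar\psi),\Gamma].$$

With $\varrho=e^{x/8}$, Lemma A.1(b) therefore gives $\|\varrho(v-\bar u)\|_{L^2}\le C(1+A^{1/2})$.

Multiplying the equation for $\delta$ by $\varrho^2\delta$, we obtain

$$\frac12\dot A=\frac18\int\varrho^2(-V+Vh_1+v_1)\,\delta^2-\int\varrho^2\delta\,(Vh+v-\bar u)\cdot\nabla\bar\omega. \tag{4.1}$$

To justify this, first use the weights $\min(\varrho,Ne^{-|x|/8})$. The same computation bounds the derivative of the truncated integral $A_N$ by $C(1+|V|)(1+A_N)$, uniformly in $N$. Hence $A$ is bounded on bounded time intervals, and (4.1) follows in integrated form as $N\to\infty$.

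The functions $v$ and $\delta$ are bounded, and $\varrho^2|h|$ is integrable. For $V\ge V_1$ with $V_1$ large, (4.1) thus gives

$$\frac12\dot A\le-\frac V8A+CV(1+A^{1/2})+C(1+A)\le-\frac V{16}A+C'V .$$

It follows that $A\le\max(K,16C')$. ∎

**The Flow Near the Body.** Lemma 4.1 controls the fluid that the body is about to meet. The next lemma follows that fluid past the body.

**Lemma 4.2.** *For every $\theta>0$ there is $L$ with the following property. If $V\ge V_1$ on $[0,t]$, $V(t)\ge L$ and $X(t)\ge L$, then*

$$|f(v(t))-g(\xi(t))|\le\theta .$$

*Proof.* Otherwise there are solutions, indexed by $j$, and times $t_j$ at which the inequality fails, while $V_j(t_j)\to\infty$ and $X_j(t_j)\to\infty$. We may assume that $\Gamma_j\to\Gamma$ and that $\xi_j(t_j)\to\xi$ modulo $\ell$. We will show that $\omega_j(t_j)\to\omega^\xi$ in $L^2_{\rm loc}$.

Fix $S>0$, and let $t_j'$ be the time at which $X_j=X_j(t_j)-S$. By (2.4), $d(V^2)/dX$ is bounded. Hence $V_j\to\infty$ uniformly on $[t_j',t_j]$. In particular $t_j-t_j'\to0$, and $\xi_j(t_j')\to\xi-S$ modulo $\ell$.

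Let $Z_j$ be the area-preserving map which sends the position of a particle at time $t_j$ to its position at time $t'_j$. With $X$ as the independent variable, particles follow the field $b+v_j/V_j$. Since $b$ is Lipschitz and $v_j/V_j\to0$ uniformly, Gronwall's inequality shows that $Z_j\to Z^{-S}$ uniformly. Conservation of vorticity gives

$$\omega_j(t_j)=\bar\omega_j(t_j')\circ Z_j+\delta_j(t_j')\circ Z_j .$$

Let $\mathcal K\subset\mathcal F'$ be compact. By Proposition 3.1,

$$Z^{-S}-Se\longrightarrow(\tau,\Psi)\quad\text{uniformly on }\mathcal K\text{ as }S\to\infty .$$

Consequently the first term tends to $\omega^\xi$ uniformly on $\mathcal K$, if we let $j\to\infty$ and then $S\to\infty$. Moreover, for large $S$ and then large $j$, the set $Z_j(\mathcal K)$ lies in $\{x\ge S-C_{\mathcal K}\}$. By Lemma 4.1, the second term has norm at most $Ce^{-(S-C_{\mathcal K})/8}$ in $L^2(\mathcal K)$.

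Thus $\omega_j(t_j)\to\omega^\xi$ in $L^2(\mathcal K)$. The vorticities are uniformly bounded and $\mathcal F'$ has full measure, so the convergence holds on every bounded part of $\mathcal F$.

By Lemma A.1(a),(c) and the integrability of $\nabla h$, we conclude that $f(v_j(t_j))\to f(v[\omega^\xi,\Gamma])$. The values $f(v[\omega^{\xi_j(t_j)},\Gamma_j])$ have the same limit, which is a contradiction. ∎

**Summary.** We can now state the law of motion for a fast body.

**Theorem 4.3.** *Fix a current, a body and $K>0$, and let $F$ be the thrust (1.1). The following statements hold for all solutions with data in $\mathcal D_K$.*

1. *For every $\theta>0$ there are constants $V_\theta$ and $C_\theta$ such that, if $V\ge V_\theta$ on $[0,T]$, then*
$$\Big|\tfrac12MV(T)^2-\tfrac12MV(0)^2-FX(T)\Big|\le\theta X(T)+C_\theta. \tag{4.2}$$
2. *If $F>0$, there is $V_0$ such that $V(0)\ge V_0$ implies*
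$$\lim_{t\to\infty}\frac{V(t)}t=\frac FM .$$
3. *If $F<0$ and $\theta<|F|$, the speed falls below $V_\theta$ within the distance $\big(\frac12MV(0)^2+C_\theta\big)/(|F|-\theta)$.*

*Proof.* By Proposition 3.2, the function $G(\xi)=\int_0^\xi(g-F)$ is periodic, and hence bounded. Put $Q=\frac12MV^2-G(\xi(t))$. Since $\dot\xi=V-c$, equation (2.3) gives

$$\dot Q-FV=(f-g)V+c\,(g-F), \tag{4.3}$$

where $f=f(v(t))$ and $g=g(\xi(t))$ are bounded.

Apply Lemma 4.2 with $\theta/2$, and take $V_\theta\ge\max(V_1,L)$ large. The right side of (4.3) is then at most $\theta V$ in absolute value once $X\ge L$, and at most $CV$ before that. Integration gives (4.2), and statement 3 follows at once.

Suppose that $F>0$ and take $\theta=F/2$. Choose $V_0$ with $\frac12MV_0^2>\frac12MV_\theta^2+C_\theta$. If $V(0)\ge V_0$, then (4.2) shows that $V$ cannot reach $V_\theta$. Hence $X\to\infty$, and (4.2) gives $V\to\infty$.

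Lemma 4.2 now applies with every $\theta$ for large $t$, so (4.3) yields $dQ/dX\to F$. Therefore $V^2/X\to2F/M$. This means that $\frac{d}{dt}\sqrt X\to\sqrt{F/2M}$. It follows that $X\sim Ft^2/2M$ and $V\sim Ft/M$. ∎

By (2.4), linear growth of the speed is the fastest possible.

## 5 The Sign of the Thrust

It remains to decide when the drift lowers the energy of a current.

**Cellular Flows.** For $k>0$, consider the steady currents

$$\psi_*=\cos(kx)\cos(\pi y/2)\qquad\text{and}\qquad\psi_*=\cos(kx)\sin(\pi y). \tag{5.1}$$

They consist of one row and two rows of vortices, respectively.

**Proposition 5.1.** *In the first flow, $F>0$ for every body. In the second, $F>0$ for every body that is symmetric about $y=0$.*

*Proof.* Let $H=k^2-\partial_y^2$ with Dirichlet conditions on $(-1,1)$. A vorticity of the form $\operatorname{Re}(\alpha(y)e^{ikx})$ has energy $\frac14(\alpha,H^{-1}\alpha)_{L^2}$. The drift replaces $\alpha$ by $e^{-ikd}\alpha$, which has the same norm.

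In the first flow, $\alpha$ spans the top eigenspace of $H^{-1}$. In the second, it spans the top eigenspace among odd functions, and $d$ is even. In both cases $F\ge0$, with equality only if $e^{-ikd}$ is constant almost everywhere. By continuity, $d$ would then be constant on each side of $q_*$. This is impossible because $d$ is unbounded. ∎

**Small Bodies.** Let $\mathcal B_1$ be any shape with the origin in its interior. Fix $z_0=(0,y_0)\in\mathcal C$, and consider the body $\mathcal B=z_0+\varepsilon\mathcal B_1$. Its drift is concentrated near $y_0$. In the next two statements, constants may depend on $\mathcal B_1$, $y_0$ and the current, but not on $\varepsilon$.

**Lemma 5.2.** *For small $\varepsilon$ we have $|q_*-y_0|\le C\varepsilon$, $m_a\ge\varepsilon^2/C$, and*

$$d(q)\le C\varepsilon\,\lambda\Big(\frac{|q-q_*|}{\varepsilon}\Big),\qquad\lambda(s)=\frac{\log(2+1/s)}{(1+s)^3}. \tag{5.2}$$

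*Proof.* Put $r=|z-z_0|$. Let $\Psi^0$ be the stream function of the flow without circulation past $\mathcal B$ in the whole plane, normalized by $\Psi^0-y\to0$ at infinity. By scaling, $|\nabla^j(\Psi^0-y)|\le C\varepsilon^2r^{-1-j}$ for $j\le2$. A conformal map to the exterior of a disc shows that $\nabla\Psi^0$ has exactly two zeros. Both lie on $\partial\mathcal B$ and are nondegenerate.

The harmonic function $\Psi-\Psi^0$ is $O(\varepsilon^2)$ on the walls and tends to zero at both ends. On $\partial\mathcal B$ it is constant and has zero flux. By the maximum principle and Hopf's lemma, it is $O(\varepsilon^2)$ everywhere.

Schauder estimates at scale $r$ now give $|\nabla^j(\Psi-\Psi^0)|\le C\varepsilon^2r^{-j}$ for $j=1,2$, in a fixed neighborhood of $z_0$. Outside this neighborhood, $\eta$ is a harmonic function of size $O(\varepsilon^2)$ which vanishes on the walls, so $|h|\le C\varepsilon^2e^{-|x|/2}$. Altogether,

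$$|\Psi-y|\le C\varepsilon,\qquad|h|\le C\varepsilon^2r^{-2}\qquad\text{in }\mathcal F. \tag{5.3}$$

Moreover, in the variable $(z-z_0)/\varepsilon$, the field $b$ converges in $C^1$ on bounded sets to the whole-plane flow. The first two assertions follow.

Fix $R$ large, so that in particular $|h|\le\frac12$ for $r\ge R\varepsilon$. Suppose first that $|q-q_*|\ge2R\varepsilon$. By (5.3), the trajectory $z_q$ stays at vertical distance at least $|q-q_*|/2$ from $z_0$, and $dx/ds\le-\frac12$ along it. Thus

$$d(q)\le C\varepsilon^4\int\frac{dx}{(|x|+|q-q_*|)^4}\le C\varepsilon^4|q-q_*|^{-3}.$$

Suppose next that $|q-q_*|\le2R\varepsilon$. The parts of the trajectory with $|x|\ge R\varepsilon$ contribute at most $C\varepsilon$ to $d(q)$. The rest lies in a disc $r\le C\varepsilon$, where $|h|\le C$. It remains to bound the time spent there.

The field $b$ is tangent to $\partial\mathcal B$ and, after rescaling, $C^1$-close to the whole-plane flow. In the disc it therefore has exactly two zeros $z_\pm\in\partial\mathcal B$, and $|b|$ is comparable to $\min_\pm|z-z_\pm|/\varepsilon$. Put $\phi=\Phi-x$, so that $|\nabla\phi|=|\nabla\Psi|=|b|$. For the zero nearer to $z$,

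$$|\phi(z)-\phi(z_\pm)|+|\Psi(z)-q_*|\le C|z-z_\pm|^2/\varepsilon\le C\varepsilon|b(z)|^2 .$$

Along the trajectory $ds=d\phi/|b|^2$, and $\phi$ varies by at most $C\varepsilon$ in the disc. The time spent there is thus at most

$$C\varepsilon\int_{|\sigma|\le C\varepsilon}\frac{d\sigma}{|\sigma|+|q-q_*|}\le C\varepsilon\log\Big(2+\frac{\varepsilon}{|q-q_*|}\Big).$$

This proves (5.2). ∎

For a general current, define

$$\kappa(y)=-\langle\partial_x\psi_*\,\partial_x\omega_*\rangle(y).$$

Since $\partial_x\psi_*$ vanishes on the walls, integration by parts gives

$$\int_{-1}^1\kappa\,dy=\int_{-1}^1\langle|\nabla\partial_x\psi_*|^2\rangle\,dy. \tag{5.4}$$

Hence $\kappa$ is positive somewhere unless the current is parallel.

**Proposition 5.3.** *As $\varepsilon\to0$,*

$$F=\tfrac12\kappa(y_0)\int d^2\,dy+O(\varepsilon^4),\qquad C^{-1}\varepsilon^3\le\int d^2\,dy\le C\varepsilon^3 .$$

*In particular, if $\kappa(y_0)\ne0$, then $F$ has the sign of $\kappa(y_0)$ for small $\varepsilon$.*

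*Proof.* Put $\beta=\omega_*(x-d(y),y)-\omega_*$. Expanding the quadratic form $\mathcal E$ gives

$$F=\int\langle\psi_*\beta\rangle\,dy-\mathcal E(\beta).$$

For $\varphi$ vanishing on the walls, $\sup_y\langle\varphi^2\rangle\le C\int\langle|\partial_y\varphi|^2\rangle\,dy$. Applying this to the stream function of $\beta$, we find

$$\mathcal E(\beta)\le C\Big(\int\langle\beta^2\rangle^{1/2}dy\Big)^2\le C\Big(\int d\,dy\Big)^2 .$$

Next let $P(s,y)=\langle\psi_*(x,y)\,\omega_*(x-s,y)\rangle$, so that $\langle\psi_*\beta\rangle=P(d(y),y)-P(0,y)$. Averaging (2.5) over $x$ shows that $\langle\partial_x\psi_*\,\omega_*\rangle$ does not depend on $y$. It vanishes on the walls, so $\partial_sP(0,y)=0$. Also $\partial_s^2P(0,y)=\kappa(y)$, and $\partial_s^3P$ is bounded. Therefore

$$F=\frac12\int\kappa\,d^2\,dy+O\Big(\int d^3\,dy+\Big(\int d\,dy\Big)^2\Big).$$

By (5.2), the error term and $\int|y-y_0|\,d^2\,dy$ are both $O(\varepsilon^4)$, and $\int d^2\le C\varepsilon^3$.

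Finally, $\int d=m_a\ge\varepsilon^2/C$. Since $\lambda$ is integrable, at least half of this integral comes from an interval of length $C\varepsilon$. The Cauchy–Schwarz inequality then gives $\int d^2\ge\varepsilon^3/C$. ∎

Drag occurs as well. Take a periodic row of disjoint radial vortices with stream function $\exp(-1/(\frac14-r^2))$ for $r<\frac12$, extended by zero. This is a steady current. Near the rim of each vortex, $\partial_r\psi_*$ and $\partial_r\omega_*$ are both negative. Hence $\kappa<0$ on lines that graze the vortices, and statement 3 of Theorem 4.3 applies to small bodies moving along these lines.

**Conclusions.** We collect the consequences in the following theorem.

**Theorem 5.4.**

1. *In the first flow of (5.1), every body obeys (1.2) with $F>0$, provided that its data lie in $\mathcal D_K$ and its initial speed is large enough. Its shape, mass and circulation are arbitrary.*
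2. *For every current that is not parallel, there is an open interval of heights $y_0$ at which the same is true of all sufficiently small bodies of any given shape. For a parallel current, $F=0$ for every body.*
3. *Let a body and its mass distribution be symmetric about $y=0$, and let $\omega_*$ and $F$ belong to the second flow of (5.1). Given any $V(0)>0$, take $\Gamma=0$ and $\omega_0=a\omega_*$, with $a>0$ sufficiently small. Then the equations for the body **without a guide**, free to translate and rotate, have a global smooth solution with these data for which $V(t)/t\to a^2F/M>0$.*

*Proof.* Statements 1 and 2 follow from Theorem 4.3, Propositions 5.1 and 5.3, and (5.4). For a parallel current the two vorticities in (1.1) coincide.

For statement 3, note that the construction in Proposition 2.1 keeps the vorticity odd in $y$. The pressure is then even in $y$, so the lateral force and the torque vanish. The guide exerts no force and can be removed. Finally, (2.1) is invariant under the scaling

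$$(u,p,X)(t)\mapsto\big(a\,u(at),\ a^2p(at),\ X(at)\big).$$

This turns the threshold $V_0$ of Theorem 4.3 into $aV_0$, and the thrust into $a^2F$. ∎

## 6 Conclusions and Outlook

The Neumann connection thus accounts for two forces. Its curvature, paired with the circulation, gives the Kutta–Zhukowski lift. Its holonomy, acting on the ambient vorticity, gives a thrust or drag along the path, and this force does work. We close with some questions that our argument does not settle.

**Asymmetric Free Motion.** The free solutions of Theorem 5.4 are symmetric, and we do not claim that they are stable under asymmetric perturbations. When the body can move sideways, the lift on it is of order $V$, and its mean value must be controlled to order one.

**The Whole Plane.** Lemma 4.1 relies on the exponential decay of disturbances in a channel. In the plane they decay only algebraically, and an unstable flow may break up before the body arrives. We do not know whether (1.2) can hold there.

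**Three Dimensions.** In space the drift also stretches vortex lines, which can raise the energy of the wake. It would be interesting to know which sign then prevails.

## Appendix A: The Stream Function

**Lemma A.1.** *For bounded $\omega$ and any $\Gamma$, problem (2.2) has exactly one bounded solution $\psi$. With $v=\nabla^\perp\psi$, the following hold.*

(a) *The function $\psi$ is bounded, and $v$ is bounded, log-Lipschitz and uniformly locally in $H^1$. All these bounds are at most $C(\|\omega\|_\infty+|\Gamma|)$.*

(b) *If $\varrho(x)>0$ is locally Lipschitz and $|\varrho'|\le\varrho/2$, then*
$$\|\varrho\psi\|_{L^2}+\|\varrho v\|_{L^2}\le C\big(\|\varrho\omega\|_{L^2}+\varrho(0)|\Gamma|\big).$$

(c) *If $\omega_j$ is uniformly bounded, $\omega_j\to\omega$ in $L^2_{\rm loc}$ and $\Gamma_j\to\Gamma$, then $v_j\to v$ uniformly on bounded sets.*

*The same statements hold in the empty channel, without $\Gamma$.*

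*Proof.* The weak form of (2.2) is

$$\int\nabla\psi\cdot\nabla\varphi=-\int\omega\varphi-\Gamma\,\varphi|_{\partial\mathcal B},$$

for test functions $\varphi$ that vanish on the walls and are constant on $\partial\mathcal B$.

To prove (b), replace $\varrho$ by $\min(\varrho,Ne^{-|x|/2})$, and let $N\to\infty$ at the end. We may also assume that $\varrho$ is constant on an interval $[-R,R]$ containing the projection of $\mathcal B$. Inserting such a constant piece changes $\varrho$ by at most a fixed factor.

Extend $\psi$ into $\mathcal B$ by its constant boundary value. Poincaré's inequality in $y$ gives $\|\varrho\psi\|_{L^2(\mathcal C)}\le\frac2\pi\|\varrho v\|_{L^2}$. In particular, $\varrho(0)\,|\psi|_{\partial\mathcal B}|\le C\|\varrho v\|_{L^2}$. Taking $\varphi=\varrho^2\psi$, we obtain

$$\|\varrho v\|_{L^2}^2\le\tfrac2\pi\|\varrho v\|_{L^2}^2+C\big(\|\varrho\omega\|_{L^2}+\varrho(0)|\Gamma|\big)\|\varrho v\|_{L^2}.$$

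This proves (b), and with it uniqueness.

For compactly supported $\omega$, the Lax–Milgram theorem gives a solution. The estimate (b) with $\varrho=e^{-|x-x_0|/2}$ bounds it in $H^1$ near every $x_0$, by $C(\|\omega\|_\infty+|\Gamma|)$. Standard local elliptic estimates then give (a). Existence for general $\omega$ follows by truncation and compactness. Statement (c) follows from (a), the Arzelà–Ascoli theorem and uniqueness. ∎

To construct $\eta$, take $\zeta\in C_c^\infty(\mathcal C)$ equal to $1$ near $\mathcal B$, and put $\eta=-\zeta y+\psi[\Delta(\zeta y),0]$. Statement (b) with $\varrho=e^{|x|/2}$, together with local elliptic estimates, shows that $\eta$ and its derivatives are $O(e^{-|x|/2})$.
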